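\documentclass{amsart}
\usepackage{amsmath,amssymb,tikz-cd}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\Kbar}{\overline K}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dlog}{dlog}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
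\newtheorem{example}[thm]{Example}

\title{Mirrors of Weinstein manifolds are maximally degenerate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The SYZ approach to mirror symmetry starts by assuming a maximal degeneration. We prove that homological mirror symmetry forces one: a variety whose derived category is the wrapped Fukaya category of a Weinstein manifold has a logarithmic volume form with non-zero residue at a corner of each normal crossings compactification. The reason is that every such Fukaya category has a Calabi--Yau structure which comes from algebraic $K$-theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega$ be a non-zero regular $n$-form on a smooth connected complex variety $U$ of dimension $n$. Given a smooth compactification $\bar U$ with simple normal crossings boundary, the \emph{strata} are $\bar U$ and the components of the intersections of boundary divisors, and the \emph{corners} are the strata of dimension $0$. We call $\Omega$ \emph{maximally degenerate} if, on every such compactification,
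\begin{enumerate}
\item it has at most simple poles, and hence an iterated residue on each stratum,
\item each non-zero residue on a stratum of positive dimension has a pole, and
\item the residues at the corners are integers.
\end{enumerate}
Repeated use of the second condition leads from $\bar U$ to a corner with non-zero residue. There $\Omega$ is asymptotic to a multiple of $\dlog z_1\wedge\dots\wedge\dlog z_n$, and the tori $|z_i|=\epsilon_i$ are the fibres of the SYZ picture.

\begin{example}\label{ex:local}
The local models for the Gross--Siebert singular fibres are
\begin{equation}
X_{a,b}=\{x_0\cdots x_a=1+y_1+\dots+y_b\}\subset \bC^{a+1}\times(\bC^*)^b .
\end{equation}
Abouzaid and Sylvan \cite{AS} showed that $X_{a,b}$ and $X_{b,a}$ are homologically mirror. The volume form $\bigwedge_{i\geq1}\dlog x_i\wedge\bigwedge_j\dlog y_j$ is maximally degenerate (see Proposition \ref{prop:Kform}). If we allow $y_1$ to vanish, we obtain $\bA^{a+1}\times(\bC^*)^{b-1}$, which is again smooth, affine and Calabi--Yau, but carries no such form.
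\end{example}

The same feature is visible in the mirrors of very affine hypersurfaces \cite{GS}, in log Calabi--Yau surfaces \cite{HK,Va}, and in cluster varieties \cite{Hl,HS}. It is a standing hypothesis of the Gross--Hacking--Keel programme \cite{GHK}, under the name of maximal boundary. Our first result is that it cannot be avoided.

Throughout, $X$ is a Weinstein manifold of finite type and dimension $2n\geq2$, with a trivialisation of its canonical bundle. We write $\cW(X)$ for the idempotent complete derived wrapped Fukaya category, which is $\bZ$-graded and $\bZ$-linear, and $\cW(X)_k$ for its base change to a field $k$. A separated scheme $Y$ of finite type over $k$ is a \emph{mirror} of $X$ if there is a $k$-linear equivalence of dg categories $\cW(X)_k\simeq D^b\Coh Y$.

\begin{thm}\label{thm:mirror}
If a reduced complex scheme $Y$ is a mirror of $X$, then each component of its smooth locus has dimension $n$, and carries a nowhere vanishing $n$-form which is maximally degenerate.
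\end{thm}

\begin{cor}\label{cor:none}
A smooth complex variety $Y$ of positive dimension is not the mirror of any Weinstein manifold in each of the following cases:
\begin{enumerate}
\item $Y$ is proper.
\item $Y$ is dominated by $\bA^1\times Z$, with $\dim Z=\dim Y-1$.
\item $Y$ is the complement of an anticanonical divisor $D$ in a smooth projective variety $\bar Y$, and $(\bar Y,D)$ is not a log canonical pair with maximal boundary.
\end{enumerate}
\end{cor}

This excludes affine space, all smooth toric varieties other than tori, and the complement of a smooth plane cubic. In dimension $2$, the third case is a converse to the theorem of Hacking and Keating \cite{HK}: the complement of an anticanonical curve has a Weinstein mirror, after a deformation of the pair, exactly when the curve is singular and nodal. Corollary \ref{cor:LG} gives the corresponding statement for Landau--Ginzburg models.

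\begin{rem}
The general constraints on $\cW(X)$ that we know of are its smoothness and Calabi--Yau structure \cite{Ga1}, the surjection from $H^n(X;\bZ)$ to the Grothendieck group of the twisted complexes \cite{La}, and its failure to be proper under additional hypotheses \cite{Ga2}. None of them distinguishes $\bA^n$ from $(\bC^*)^n$. When $X$ is itself an affine log Calabi--Yau variety with maximal boundary, Pomerleano \cite{Po} obtains a degeneration of $\operatorname{Spec}SH^0(X)$ from the boundary of $X$. Theorem \ref{thm:mirror} assumes nothing about $X$ at infinity.
\end{rem}

In \cite{AS}, the mirror is recovered as a moduli space of objects of the Fukaya category. Our main result applies to all such moduli spaces, whether or not a mirror exists. A \emph{family of objects} over a smooth connected variety $U$ is a linear functor $\Phi\colon\cW(X)_k\to\Perf U$. Taking the fibre at a closed point $y$ gives a module $P_y$ over $\cW(X)_k$. The family is \emph{point-like at $y$} if the induced map
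\begin{equation}\label{eq:pointlike}
\Lambda^*T_yU=\Ext^*_U(\cO_y,\cO_y)\longrightarrow\Ext^*(P_y,P_y)
\end{equation}
is an isomorphism. The basic example is an exact graded Lagrangian torus with its rank one local systems.

\begin{thm}\label{thm:family}
If a family of objects over a complex variety $U$ is point-like at some point, then $U$ has dimension $n$, and carries a maximally degenerate $n$-form which is non-zero at every point where the family is point-like.
\end{thm}

The method also constrains the arithmetic of mirrors:

\begin{thm}\label{thm:arithmetic}
Let $Y$ be a smooth connected mirror of $X$ over $k$.
\begin{enumerate}
\item If $k=\bC$ and $n\leq5$, the form in Theorem \ref{thm:mirror} may be chosen so that all its periods lie in $(2\pi i)^n\bQ$.
\item If $k=\overline{\bF}_p$, then $Y$ has a nowhere vanishing $n$-form which is a sum of forms $\dlog f_1\wedge\dots\wedge\dlog f_n$ with $f_i\in k(Y)^*$. In particular, $Y$ is Frobenius split.
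\end{enumerate}
\end{thm}

All of these statements follow from a new structure on the Fukaya category. For a $\bC$-linear category, let $\Kbar(\cC)=K(\cC)\otimes_{K(\bC)}\bZ$ denote its \emph{$K$-theory modulo constants} (see Section \ref{sec:Kbar}).

\begin{thm}\label{thm:K}
For every $X$, the category $\cW(X)_k$ is smooth, and has an $n$-dimensional Calabi--Yau structure which is the Chern character of a class in
\begin{enumerate}
\item $\Kbar_n(\cW(X)_\bC)$, if $k=\bC$,
\item $K_n(\cW(X))\otimes\bQ$, if $k=\bC$ and $n\leq5$,
\item $K_n(\cW(X)_k)\otimes\bZ_{(p)}$, if $k=\overline{\bF}_p$.
\end{enumerate}
\end{thm}

For a cotangent bundle, the model for this class is the image of the fundamental class under the assembly map, which for a torus is the symbol $\{z_1,\dots,z_n\}$. In general we build it by induction on dimension, cutting a Lefschetz fibration into pieces. Calabi--Yau structures were glued from local pieces by Brav and Dyckerhoff \cite{BD}, Shende and Takeda \cite{ST}, and Christ \cite{Ch}, and we rely on the formalism of \cite{BD}. What we add is that the gluing can be carried out in $K$-theory, and that this restricts the geometry of the mirror. On the algebraic side, forms coming from $K$-theory are familiar from cluster varieties \cite{FG} and toric hypersurfaces \cite{DK}, and a recursive condition on residues like ours appears in \cite{ABL}.

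\begin{rem}
Our conditions are necessary, and we do not prove that they are sufficient. We also do not identify our Calabi--Yau structure with the one in \cite{Ga1}. The bound $n\leq5$ comes from the group $K_5(\bZ)\otimes\bQ$, and we do not know whether it can be removed.
\end{rem}

\section{Volume forms on mirrors}

In this section we assume Theorem \ref{thm:K}, and deduce the other results of the introduction. Categories are small dg categories, considered up to Morita equivalence, and all constructions are derived.

\subsection{$K$-theory modulo constants}\label{sec:Kbar}

Write $K$ for connective algebraic $K$-theory, and $HH$ and $HC^-$ for Hochschild and negative cyclic homology relative to the ground field. The Chern character $\ch\colon K\to HC^-$ is a transformation of lax symmetric monoidal functors \cite{BGT}. On $\bC$-linear categories, it is therefore a map of modules over the ring map $K(\bC)\to HC^-(\bC)$. The source of this ring map is connective, and the target has no homotopy in positive degrees, so it factors through $K_0(\bC)=\bZ$. We obtain a natural multiplicative transformation
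\begin{equation}
\ch\colon\Kbar(\cC)=K(\cC)\otimes_{K(\bC)}\bZ\longrightarrow HC^-(\cC).
\end{equation}
Like $K$, the functor $\Kbar$ commutes with filtered colimits and takes semi-orthogonal decompositions to direct sums. By construction, $\Kbar(\bC)=\bZ$ is concentrated in degree $0$.

For a commutative $\bC$-algebra $R$, compose $\ch$ with the map to $HH_j(R)$ and with the ring homomorphism $r_0\otimes\dots\otimes r_j\mapsto\frac1{j!}r_0\,dr_1\wedge\dots\wedge dr_j$. This gives
\begin{equation}
\dlog\colon\Kbar_j(R)\longrightarrow\Omega^j_{R/\bC},
\end{equation}
which is multiplicative, and takes the class $\{t\}$ of a unit to $dt/t$.

\begin{defin}
Let $F$ be a function field of transcendence degree $d$ over $\bC$. A \emph{$K$-form} is an element of the image of $\dlog\colon\Kbar_d(F)\to\Omega^d_{F/\bC}$.
\end{defin}

\subsection{Residues}

The goal of this subsection is the following result:

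\begin{prop}\label{prop:Kform}
A non-zero regular top degree form on a smooth connected variety is maximally degenerate if it is a $K$-form.
\end{prop}

\begin{lem}\label{lem:residue}
A $K$-form has at most a simple pole along each prime divisor of a smooth model of $F$, and its residue is a $K$-form on the function field of the divisor.
\end{lem}
\begin{proof}
Let $R$ be the local ring of the divisor, $t$ a uniformiser, and $\kappa$ the residue field. Choose an isomorphism of $\bC$-algebras $\hat R\cong\kappa[[t]]$, and set $\hat F=\kappa((t))$. In Quillen's localisation sequence, the boundary map $K_j(\hat F)\to K_{j-1}(\kappa)$ is split, up to sign, by multiplication with $\{t\}$. Restriction and multiplication with $\{t\}$ thus define an equivalence of $K(\bC)$-modules
\begin{equation}
K(\hat R)\oplus K(\kappa)[1]\simeq K(\hat F).
\end{equation}
After tensoring with $\bZ$, we see that the image in $\Kbar_d(\hat F)$ of any $\xi\in\Kbar_d(F)$ has the form $\xi'+\{t\}\xi''$, with $\xi'\in\Kbar_d(\hat R)$ and $\xi''\in\Kbar_{d-1}(\kappa)$.

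The differential of $R$ extends continuously to a derivation $\hat R\to\hat R\otimes_R\Omega^1_{R/\bC}$, and similarly for $F$. In $\hat F\otimes_F\Omega^d_{F/\bC}$ we therefore have
\begin{equation}
\dlog\xi=\dlog\xi'+\frac{dt}{t}\wedge\dlog\xi'',
\end{equation}
where $\dlog\xi'$ and $\dlog\xi''$ have no pole. The pole of $\dlog\xi$ is thus at most simple, with residue $\dlog\xi''$.
\end{proof}

\begin{lem}\label{lem:holomorphic}
If $d>0$, a $K$-form which is holomorphic on a smooth proper model of $F$ vanishes.
\end{lem}
\begin{proof}
Call the form $\eta$. It is the image of a class in $\Kbar_d(U)$ for some smooth affine model $U$. Let $Z$ be a projective normal crossings compactification of $U$. Holomorphic forms are birational invariants, so $\eta$ is holomorphic on $Z$. Proposition \ref{prop:Hodge} in the appendix asserts that the class of the complex conjugate $\bar\eta$ vanishes in
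\begin{equation}
H^d(U;\bC)/F^1=H^d(Z,\cO_Z).
\end{equation}
By the Hodge decomposition for $Z$, this implies that $\eta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Kform}]
By Lemma \ref{lem:residue}, the poles are simple and all iterated residues are $K$-forms. Lemma \ref{lem:holomorphic} then gives the second condition. The third holds because $\Kbar_0(\bC)=\bZ$.
\end{proof}

\subsection{Families of points}\label{sec:families}

Let $\cC$ be a smooth category over a field $k$, and let $\cC^!$ be the dual of its diagonal bimodule. A class $\omega\in HH_n(\cC)$ is the same as a bimodule map $\cC^![n]\to\cC$. An \emph{$n$-dimensional Calabi--Yau structure} is a class in $HC^-_n(\cC)$ for which this map is an equivalence.

For a functor $f\colon\cC\to\cD$ between smooth categories, write $f_!$ for extension of scalars on bimodules. The class $f_*\omega$ corresponds to the composite
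\begin{equation}\label{eq:composite}
\cD^![n]\longrightarrow f_!\cC^![n]\xrightarrow{\ \omega\ }f_!\cC\longrightarrow\cD,
\end{equation}
in which the last map is the counit and the first is its dual \cite[Section 4]{BD}. If the target is $\Perf k$, the functor is a module $P$ with finite dimensional cohomology, and \eqref{eq:composite} becomes
\begin{equation}\label{eq:module}
k[n]\longrightarrow\End(P)[n]\xrightarrow{\ \omega_P\ }\End(P)^\vee\longrightarrow k,
\end{equation}
where the outer maps are the unit of $\End(P)$ and its linear dual.

\begin{lem}\label{lem:nonvanishing}
Assume that $k$ is algebraically closed. Let $\omega$ be an $n$-dimensional Calabi--Yau structure on $\cC$, let $U$ be a smooth connected affine variety, and let $\Phi\colon\cC\to\Perf U$ be point-like at $y$. Then $\dim U=n$, and the form $\Phi_*\omega\in HH_n(U)=\Omega^n(U)$ is non-zero at $y$.
\end{lem}
\begin{proof}
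Let $Q\colon\Perf U\to\Perf k$ be the fibre at $y$, set $P=Q\circ\Phi$, and let $\rho\colon\End(Q)\to\End(P)$ be the map inducing \eqref{eq:pointlike}. Applying $Q_!$ to \eqref{eq:composite} gives
\begin{equation}
(\Phi_*\omega)_Q=\rho^\vee\circ\omega_P\circ\rho .
\end{equation}
The three maps on the right are equivalences, so the left hand side is an isomorphism $\Lambda^*T_yU[n]\cong(\Lambda^*T_yU)^\vee$. Comparing degrees gives $\dim U=n$. The assignment $\eta\mapsto\eta_Q$ is $\cO(U)$-linear, and the maximal ideal of $y$ annihilates $\Lambda^*T_yU$. A form vanishing at $y$ would therefore induce the zero map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Let $\xi$ be the class from Theorem \ref{thm:K}(1). The forms $\dlog\Phi_*\xi$ on the affine open subsets of $U$ glue to a regular $n$-form $\Omega$. By Lemma \ref{lem:nonvanishing}, we have $\dim U=n$, and $\Omega$ is non-zero wherever the family is point-like. Since $\Omega$ is a $K$-form, Proposition \ref{prop:Kform} applies.
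\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Let $U$ be a component of the smooth locus. Restriction $D^b\Coh Y\to\Perf U$ is a localisation, so it induces a fully faithful functor on modules. It is thus point-like at every point, and Theorem \ref{thm:family} applies.
\end{proof}

\subsection{Anticanonical divisors}

Let $D$ be an effective anticanonical divisor on a smooth projective variety $\bar Y$ of dimension $n$, and let $\Omega_D$ be an $n$-form with divisor $-D$. Recall that the pair is log canonical if $\Omega_D$ has at most simple poles on a log resolution. It then has maximal boundary if $n$ of the polar divisors on the resolution meet at a point.

\begin{proof}[Proof of Corollary \ref{cor:none}]
Suppose that $Y$ is a mirror, and let $\Omega$ be the form from Theorem \ref{thm:mirror}. If $Y$ is proper, then $\Omega$ has no pole, which is a contradiction.

In the second case, we may assume that $Z$ is smooth. Forms with logarithmic poles pull back to forms with logarithmic poles, and $\bA^1\times Z$ has no non-zero such form in top degree, because $\bA^1$ has none.

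In the third case, write $\Omega=h\,\Omega_D$, with $h$ regular on $Y$. Along each component of $D$, the form $\Omega$ has a pole of order at most $1$, and $\Omega_D$ has one of order at least $1$. Hence $h$ is regular on $\bar Y$, and is constant. A multiple of $\Omega_D$ is thus maximally degenerate, so the pair is log canonical with maximal boundary.
\end{proof}

For Landau--Ginzburg models, the divisor need not be given in advance:

\begin{cor}\label{cor:LG}
Let $X\to\bC$ be a Weinstein Lefschetz fibration with $n\geq2$ and $\cW(X)_\bC\neq0$. If its Fukaya--Seidel category is equivalent to $D^b\Coh\bar Y$ for a smooth projective variety $\bar Y$ of dimension $n$, then $\bar Y$ has an anticanonical divisor $D$ such that $\bar Y\setminus D$ is a mirror of $X$. In particular, $(\bar Y,D)$ is log canonical with maximal boundary.
\end{cor}
\begin{proof}
Let $\cA$ be the Fukaya--Seidel category over $\bC$, and let $f\colon\cB\to\cA$ be the cup functor from the wrapped category of the fibre. By Lemma \ref{lem:FS} below, $\cW(X)_\bC$ is the quotient of $\cA$ by the image of $f$, and $f_!\cB$ is the fibre of a bimodule map $\cA\to\cA^![n]$. Under the equivalence, this is a map $\cO_\Delta\to\Delta_*K_{\bar Y}^{-1}$, that is, an anticanonical section $s$.

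The ind-completion of the quotient consists of the quasi-coherent complexes $G$ which are annihilated by the right adjoint $f^R$. Since $f^RG$ is a retract of $f^Rff^RG$, this condition is equivalent to $ff^RG=0$. The functor $ff^R$ is given by the bimodule $f_!\cB$, so the condition says that $s$ acts invertibly on $G$. We conclude that $\cW(X)_\bC\simeq\Perf(\bar Y\setminus\{s=0\})$. This category is non-zero, so $s\neq0$, and Corollary \ref{cor:none} applies to its divisor.
\end{proof}

\begin{example}
On the del Pezzo surface $w^2=z^3+f_6(x,y)$ of degree $1$, every anticanonical curve is smooth or cuspidal. Although its derived category has a full exceptional collection, this surface therefore has no Landau--Ginzburg mirror of the kind considered in Corollary \ref{cor:LG}.
\end{example}

\subsection{Periods and Frobenius}

\begin{proof}[Proof of Theorem \ref{thm:arithmetic}]
For the first part, multiply the class from Theorem \ref{thm:K}(2) by a positive integer so that it lifts to $K_n(\cW(X))$, and let $\xi\in K_n(Y)$ be its image. The form $\Omega=\dlog\xi$ is nowhere vanishing by Lemma \ref{lem:nonvanishing}, and maximally degenerate by Proposition \ref{prop:Kform}. Its de Rham class is the component in $H^n(Y;\bC)$ of the usual Chern character of $\xi$ \cite{We}, which lies in $H^n(Y;(2\pi i)^n\bQ)$.

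For the second part, Theorem \ref{thm:K}(3) and Lemma \ref{lem:nonvanishing} give a nowhere vanishing $n$-form $\Omega$. Over the function field $F$, it is the image of a class under the Dennis trace $K_n(F)\otimes\bZ_{(p)}\to\Omega^n_{F/k}$. This map factors through $K_n(F)/p$, which is generated by symbols by the theorem of Geisser and Levine \cite{GL}. Hence $\Omega$ is a sum of products of logarithmic differentials, and is fixed by the Cartier operator $C$. The map $h\mapsto C(h\Omega)/\Omega$ is then $p^{-1}$-linear and takes $1$ to $1$, so it splits the Frobenius of $Y$.
\end{proof}

\begin{example}
Let $(\bar Y,D)$ be a surface with an anticanonical cycle, and normalise $\Omega_D$ to have period $1$ on the torus at a node. The period point of the pair is the character $\gamma\mapsto\exp(2\pi i\int_\gamma\Omega_D)$ of $H_2(\bar Y\setminus D;\bZ)$. If $\bar Y\setminus D$ is a mirror, this character must have finite order. The mirrors constructed in \cite{HK} are those for which it is trivial.
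\end{example}

\begin{example}
Consider the conic bundle $\{uv=f(x,y)\}$ over $(\bC^*)^2$, with smooth discriminant curve $C$. Restricting to the torus $u\neq0$ shows that the only top degree forms with logarithmic poles are the constant multiples of $\dlog u\wedge\dlog x\wedge\dlog y$. The circles $|u|=|v|$ over a $2$-chain $\Gamma$ with boundary on $C$ form a $3$-cycle, so the threefold can only be a mirror if
\begin{equation}
\int_\Gamma\dlog x\wedge\dlog y\in(2\pi i)^2\bQ\qquad\text{for all }\Gamma\in H_2((\bC^*)^2,C;\bZ).
\end{equation}
For $f=1+x+y+qxy$ with $q\neq0,1$, a cylinder joining the ends of $C$ at $x=0$ and $x=\infty$ has integral $\pm2\pi i\log q$. Thus $q$ must be a root of unity.
\end{example}

\section{Calabi--Yau structures from $K$-theory}

We now prove Theorem \ref{thm:K}. The argument uses few properties of $K$-theory, so we treat the three cases together. Fix a field $k$. Let $E$ be a functor from $\bZ$-linear categories to spectra which takes semi-orthogonal decompositions to direct sums. Assume that it comes with a natural transformation
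\begin{equation}
\ch\colon E(\cC)\to HC^-(\cC_k),
\end{equation}
and that $1\in HC^-_0(k)$ lies in the image of $E_0(\bZ)$.

\begin{prop}\label{prop:main}
If $E_j(\bZ)=0$ for $0<j<n$, then $\cW(X)_k$ is smooth, and there is a class $\xi\in E_n(\cW(X))$ such that $\ch\xi$ is a Calabi--Yau structure.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:K}]
Take $E(\cC)$ to be $\Kbar(\cC_\bC)$, $K(\cC)\otimes\bQ$, and $K(\cC_k)\otimes\bZ_{(p)}$ in the three cases. The required vanishing holds in the first case because $\Kbar(\bC)=\bZ$. In the second, it holds because $K_j(\bZ)$ is finite for $1\leq j\leq4$ \cite{Bo}. In the third, it holds because $K_j(\overline{\bF}_p)$ is a torsion group without $p$-torsion for $j>0$ \cite{Qu}.
\end{proof}

The rest of the section proves Proposition \ref{prop:main}. We first treat the algebra of the local pieces, and then show that $X$ is glued from them.

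\subsection{Gluing Calabi--Yau structures}

For a functor $f\colon\cB\to\cA$ between smooth categories over $k$, write $HC^-(\cA,\cB)$ for the cofibre of $f_*$. A class in $HC^-_{d+1}(\cA,\cB)$ has a boundary $\omega\in HC^-_d(\cB)$, and provides a null-homotopy of the composite \eqref{eq:composite} for $f_*\omega$. When $\omega$ is a Calabi--Yau structure, the class is a \emph{relative Calabi--Yau structure} if this null-homotopy makes
\begin{equation}\label{eq:relative}
\cA^![d]\longrightarrow f_!\cB\longrightarrow\cA
\end{equation}
a cofibre sequence.

\begin{thm}[Theorem 6.2 of \cite{BD}]\label{thm:BD}
The pushout $\cC$ of a diagram $\cP\leftarrow\cB\to\cQ$ of smooth categories is smooth. Consider a class in
\begin{equation}
\pi_{d+1}\bigl(HC^-(\cP)\sqcup_{HC^-(\cB)}HC^-(\cQ)\bigr)
\end{equation}
whose images in $HC^-_{d+1}(\cP,\cB)$ and $HC^-_{d+1}(\cQ,\cB)$ are relative Calabi--Yau structures. Then its image in $HC^-_{d+1}(\cC)$ is a Calabi--Yau structure. If $\cP$ is instead Calabi--Yau relative to $\cB\sqcup\cB'$, one obtains a relative Calabi--Yau structure on $\cB'\to\cC$. \qed
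\end{thm}

The first local piece is a disc. Let $\Sigma_m$ be the Liouville sector given by a disc with $m\geq1$ boundary lines, and let $D_1,\dots,D_m$ be arcs parallel to these lines. The category $\cW(\Sigma_m)$ consists of the perfect modules over the $A_{m-1}$ quiver. Up to shift, the arcs are the simple modules and the indecomposable module with full support. A grading of an arc determines an orientation, and we choose gradings for which the arcs are all oriented as the boundary of $\Sigma_m$, or all in the opposite way. Then
\begin{equation}\label{eq:relation}
K_0(\cW(\Sigma_m))=\bZ^m/([D_1]+\dots+[D_m]).
\end{equation}
By \cite[Theorem 5.14]{BD}, the functor $k^{\sqcup m}\to\cW(\Sigma_m)_k$ given by the arcs has a $1$-dimensional relative Calabi--Yau structure. By \eqref{eq:relation}, we may scale it to have boundary $(1,\dots,1)$.

For a $\bZ$-linear category $\cB$, tensoring with the arcs gives a functor
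\begin{equation}
\iota\colon\cB^{\sqcup m}\longrightarrow\cB\otimes\cW(\Sigma_m).
\end{equation}

\begin{lem}\label{lem:disc}
For each $\xi\in E_d(\cB)$, we have $\iota_*(\xi,\dots,\xi)=0$. If $\omega$ is a $d$-dimensional Calabi--Yau structure on $\cB_k$, then every relative class for $\iota$ with boundary $(\omega,\dots,\omega)$ is a relative Calabi--Yau structure.
\end{lem}
\begin{proof}
Since $\cW(\Sigma_m)$ has a full exceptional collection, additivity identifies $\iota_*$ with the tensor product of $E_*(\cB)$ and the quotient map in \eqref{eq:relation}. This proves the first claim.

The same description applies to $HC^-$, and shows that $\iota_*$ is surjective in all degrees. A relative class is therefore determined by its boundary. The one with boundary $(\omega,\dots,\omega)$ is the product of $\omega$ with the relative Calabi--Yau structure of the disc. Its sequence \eqref{eq:relative} is obtained by tensoring that of the disc with the equivalence $\cB_k^![d]\simeq\cB_k$, so it is a cofibre sequence.
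\end{proof}

The second local piece corresponds to a critical point.

\begin{lem}\label{lem:spherical}
Let $\omega$ be a Calabi--Yau structure of dimension $d\geq1$ on a smooth category $\cB$ over $k$, and let $g\colon\cB\to\Perf k$ be a module with $\Ext^*(g,g)\cong H^*(S^d;k)$. Then every relative class for $g$ with boundary $\omega$ is a relative Calabi--Yau structure.
\end{lem}
\begin{proof}
Consider \eqref{eq:module} for $P=g$. The complex $g_!\cB=\End(g)^\vee$ has homotopy groups $k$ in degrees $0$ and $d$, and no others. The map from it to $k$ is an isomorphism on $\pi_0$, so its fibre is $k[d]$. The map $k[d]\to g_!\cB$ is an isomorphism on $\pi_d$, because $\omega_g$ is an equivalence and the unit of $g$ is non-zero. Any null-homotopy of the composite thus identifies $k[d]$ with the fibre.
\end{proof}

\subsection{Cutting a Lefschetz fibration}

We use the following results of Ganatra, Pardon and Shende \cite{GPS}, which hold over $\bZ$:
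\begin{description}
\item[Pushout] If $X$ is the union of two Weinstein sectors which meet along a hypersurface with neighbourhood $F\times T^*[0,1]$, with $F$ Weinstein, then $\cW(X)$ is the pushout of their wrapped categories over $\cW(F\times T^*[0,1])$ (Theorem 1.28, together with generation by cocores).
\item[K\"unneth] For Weinstein $F$, the functor $\cW(F)\otimes\cW(\Sigma_m)\to\cW(F\times\Sigma_m)$ is an equivalence, compatible with inclusions of sectors (Theorem 1.5 and Corollary 1.18). In particular, $\cW(F\times T^*[0,1])\simeq\cW(F)$.
\item[Generation] The thimbles of a Weinstein Lefschetz fibration generate the wrapped category of the associated sector, which is the Fukaya--Seidel category (Corollary 1.17).
\end{description}

Assume that $n\geq2$, and set $d=n-1$. By a theorem of Giroux and Pardon \cite[Theorem 1.10]{GP}, we may deform $X$ to the total space of a Lefschetz fibration. That is, $X$ is obtained from $F\times\bC$, with $F$ Weinstein of dimension $2d$, by attaching critical handles along Legendrian lifts of exact Lagrangian spheres $V_1,\dots,V_m\subset F$, lying over disjoint angular intervals. The trivialisation of the canonical bundle of $X$ induces one for $F$. If $m=0$ then $\cW(X)=0$, so we assume that $m\geq1$.

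Cut the base along $m$ disjoint lines, each of which separates one handle from the others. This decomposes $X$ into $F\times\Sigma_m$ and $m$ sectors $X_j$, where $X_j$ is the sector of the Lefschetz fibration with fibre $F$ and single vanishing cycle $V_j$. Writing $\cB=\cW(F)$, we obtain a pushout square
\begin{equation}\label{eq:square}
\begin{tikzcd}
\cB^{\sqcup m}\ar[r,"\bigsqcup g_j"]\ar[d,"\iota"']&\bigsqcup_j\cW(X_j)\ar[d]\\
\cB\otimes\cW(\Sigma_m)\ar[r]&\cW(X).
\end{tikzcd}
\end{equation}

\begin{lem}\label{lem:thimble}
There is an equivalence $\cW(X_j)\simeq\Perf\bZ$ taking the thimble to $\bZ$.
\end{lem}
\begin{proof}
The thimble $T$ generates, so it suffices to compute its endomorphisms. View $X_j$ as a Liouville manifold stopped at the core of a page $F_0$ of the open book at infinity. We may arrange that $\partial T$ is a Legendrian lift of $V_j$ in the part $0<z<\frac12$ of a slab $F_0\times[0,1]$, with contact form $\lambda_F+dz$, and that the stop lies in $\{z=1\}$.

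Translate $\partial T$ in the $z$ direction by $\frac12$. Since $V_j$ is embedded, the translates are disjoint from $\partial T$. Then apply the flow of $(1-z)\partial_z-Z_F$, where $Z_F$ is the Liouville vector field. This is a positive contact flow which increases $z$ and converges to the stop. The resulting wrapping is cofinal \cite[Lemma 2.2]{GPS}, and never crosses $\partial T$. Hence $HW^*(T,T)=H^*(T)=\bZ$.
\end{proof}

The functor $g_j$ is thus a module over $\cB$. One expects it to be represented by $V_j$, but we only need its endomorphisms, which can be read off from the pushout formula.

\begin{lem}\label{lem:vanishing-cycle}
After base change to $k$, we have $\Ext^*(g_j,g_j)\cong H^*(S^d;k)$.
\end{lem}
\begin{proof}
Glue two copies of $X_j$ along $F$, to obtain the total space $X'$ of the fibration with vanishing cycles $(V_j,V_j)$. The trivialisation of the canonical bundle extends to $X'$. By Lemma \ref{lem:thimble}, the category $\cW(X')_k$ is the pushout of a diagram
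\begin{equation}
\Perf k\xleftarrow{\ g_j\ }\cB_k\xrightarrow{\ g_j'\ }\Perf k .
\end{equation}
A module over it is therefore a pair of complexes $M$ and $M'$, which are its values on the two thimbles, together with an equivalence of $\cB_k$-modules $M\otimes g_j\simeq M'\otimes g_j'$.

The manifold $X'$ contains a matching sphere $S$ of dimension $d+1\geq2$. It is exact, graded and spin, and meets each of the two thimbles transversely in one point. For the Yoneda module of $S$, both $M$ and $M'$ thus have rank one. Computing its endomorphisms in the fibre product of module categories gives a long exact sequence
\begin{equation}
\cdots\to H^i(S;k)\to H^i(k\oplus k)\to\Ext^i(g_j,g_j)\to H^{i+1}(S;k)\to\cdots,
\end{equation}
where $k\oplus k$ lies in degree $0$, and we have used that $HF^*(S,S)=H^*(S;k)$. The unit of $S$ maps to $(1,1)$. It follows that $\Ext^i(g_j,g_j)$ has rank one for $i=0$ and $i=d$, and vanishes otherwise.
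\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We argue by induction on $n$. We may treat the components of $X$ separately.

Suppose first that $n=1$, so that $X$ is a disc with $r$ bands. If $r=0$, the category vanishes. Otherwise, cutting at both ends of each band decomposes $X$ into $\Sigma_{2r}$ and $r$ copies of $\Sigma_2$. This expresses $\cW(X)$ as the pushout of
\begin{equation}
\cP=\cW(\Sigma_{2r})\longleftarrow\bZ^{\sqcup2r}\longrightarrow\cW(\Sigma_2)^{\sqcup r}=\cQ .
\end{equation}
Grade the cutting arcs so that they are oriented as the boundary of $\Sigma_{2r}$. In each band, both arcs then have the opposite of the boundary orientation, so Lemma \ref{lem:disc} applies to every piece, with $\cB=\bZ$ and $d=0$. If $e\in E_0(\bZ)$ lifts $1$, the class $(e,\dots,e)$ vanishes in $E_0(\cP)$ and $E_0(\cQ)$. It is thus the boundary of a class $\tilde\xi$ in $\pi_1$ of the pushout of the spectra $E(\cP)\leftarrow E(\bZ^{\sqcup2r})\to E(\cQ)$. By Lemma \ref{lem:disc}, the class $\ch\tilde\xi$ satisfies the hypotheses of Theorem \ref{thm:BD}. We take $\xi$ to be the image of $\tilde\xi$ in $E_1(\cW(X))$.

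Now suppose that $n=d+1\geq2$, and consider the square \eqref{eq:square}, with
\begin{equation}
\cP=\cB\otimes\cW(\Sigma_m),\qquad\cQ=\bigsqcup_j\cW(X_j)\simeq(\Perf\bZ)^{\sqcup m}.
\end{equation}
By induction, $\cB_k$ is smooth, and there is a class $\xi_F\in E_d(\cB)$ whose Chern character $\omega$ is a Calabi--Yau structure. The class $(\xi_F,\dots,\xi_F)$ vanishes in $E_d(\cP)$ by Lemma \ref{lem:disc}. It vanishes in $E_d(\cQ)$ because this group is $E_d(\bZ)^m=0$. It is therefore the boundary of a class
\begin{equation}
\tilde\xi\in\pi_{n}\bigl(E(\cP)\sqcup_{E(\cB^{\sqcup m})}E(\cQ)\bigr).
\end{equation}
The images of $\ch\tilde\xi$ in the two relative groups have boundary $\pm(\omega,\dots,\omega)$. The one for $\c\cP_k$ is a relative Calabi--Yau structure by Lemma \ref{lem:disc}, and the one for $\cQ_k$ is by Lemmas \ref{lem:spherical} and \ref{lem:vanishing-cycle}. By Theorem \ref{thm:BD}, the category $\cW(X)_k$ is smooth, and the image $\xi\in E_n(\cW(X))$ of $\tilde\xi$ has the required property.
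\end{proof}

Leaving one boundary component unglued gives the statement that we used for Landau--Ginzburg models:

\begin{lem}\label{lem:FS}
Let $\cA$ be the Fukaya--Seidel category of a Weinstein Lefschetz fibration $X\to\bC$ with $n\geq2$. The cup functor $f\colon\cB_k\to\cA_k$ has an $n$-dimensional relative Calabi--Yau structure, and $\cW(X)_k$ is the quotient of $\cA_k$ by its image.
\end{lem}
\begin{proof}
The category $\cA$ is the pushout in \eqref{eq:square} with $\Sigma_m$ replaced by $\Sigma_{m+1}$, and $f$ is the inclusion of the remaining boundary component. The first claim follows from the three lemmas just used and the last part of Theorem \ref{thm:BD}. To recover $X$, we glue $F\times\Sigma_1$ to this boundary. The wrapped category of this sector vanishes, so the pushout formula gives the second claim.
\end{proof}

\appendix

\section{Hodge theory of the Chern character}

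The purpose of this appendix is to prove the result used in Lemma \ref{lem:holomorphic}. For ordinary $K$-theory, it would follow from the rationality of the Chern character. This argument is not available for $\Kbar$, and we reduce instead to Grassmannians.

\begin{prop}\label{prop:Hodge}
Let $U$ be a smooth affine complex variety of dimension $d>0$, and let $\xi\in\Kbar_d(U)$. The complex conjugate of $[\dlog\xi]\in H^d(U;\bC)$ lies in the step $F^1$ of the Hodge filtration.
\end{prop}

We work with presheaves of spectra on the category of smooth complex varieties.

\begin{lem}\label{lem:Grassmannian}
Let $G$ be an $\bA^1$-invariant Nisnevich sheaf of spectra which vanishes on the point and on all finite products of Grassmannians. Then the spectrum of maps from $\Kbar$ to $G$ is zero.
\end{lem}
\begin{proof}
By a theorem of Morel and Voevodsky \cite[Theorem 4.3.13]{MV}, the presheaf of spaces $\Omega^\infty K$ is motivically equivalent to $\bZ\times Gr$, where $Gr$ is a filtered colimit of Grassmannians. Motivic equivalences are preserved by finite products. The spectrum of maps from $\Sigma^\infty_+(\Omega^\infty K)^{\times r}$ to $G$ is therefore zero for all $r\geq0$.

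Since $K$ is connective, it is the colimit of the presheaves $\Sigma^{-j}\Sigma^\infty B^j\Omega^\infty K$, and the iterated bar construction $B^j\Omega^\infty K$ is a colimit of finite powers of $\Omega^\infty K$. The spectrum of maps from $K$ to $G$ thus vanishes as well. Finally, $\Kbar$ is the realisation of the simplicial presheaf $K\otimes K(\bC)^{\otimes\bullet}\otimes\bZ$, each of whose terms is the tensor product of $K$ with a constant spectrum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Hodge}]
Let $A(U)$ denote the complex singular cochains of $U$. The Hodge filtration is induced by a map of presheaves $F^1A\to A$, obtained from logarithmic de Rham complexes by passing to the colimit over compactifications (see \cite{Be,HQ}). The cofibre has cohomology
\begin{equation}
H^j\bigl((A/F^1A)(U)\bigr)=H^j(U;\bC)/F^1=H^j(\bar U,\cO_{\bar U}).
\end{equation}
Let $G$ be the quotient of this cofibre which retains the cohomology in degrees $j>0$.

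The groups $H^j(\bar U,\cO)$ are stable birational invariants. Hence $G$ is $\bA^1$-invariant, inverts dense open immersions, and vanishes on products of Grassmannians. It also takes disjoint unions to products. In an elementary Nisnevich square over a connected base, the two open immersions are dense unless the square is trivial, so $G$ is a Nisnevich sheaf.

The Hochschild--Kostant--Rosenberg map gives a natural transformation from $HC^-$ to the shifted de Rham complex $A[2d]$ \cite{We}. On an affine variety of dimension $d$, the induced map on $\pi_d$ takes $\ch\xi$ to $[\dlog\xi]$. Complex conjugation is an automorphism of the presheaf of spectra $A$, so we may form the composite
\begin{equation}
\Kbar\xrightarrow{\ \ch\ }HC^-\longrightarrow A[2d]\xrightarrow{\ \mathrm{conj}\ }A[2d]\longrightarrow G[2d].
\end{equation}
This composite is null by Lemma \ref{lem:Grassmannian}. On the other hand, it takes $\xi$ to the image of the conjugate of $[\dlog\xi]$ in $\pi_d(G(U)[2d])=H^d(U;\bC)/F^1$.
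\end{proof}

\end{document}
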